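# Sharp well-posedness of KdV and higher-order KdV equations on the half-line

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $j\ge1$ we prove that $u_t+(-1)^{j+1}\partial_x^{2j+1}u+uu_x=0$ is locally well posed on the right half-line down to and including $H^{-j}$, and ill posed below $H^{-j}$. The boundary conditions may be any $j$ independent linear conditions on $u,\partial_xu,\dots,\partial_x^ju$. This includes Robin conditions with distinct parameters, a case left open by Gallego and Kwak. In particular, KdV on the half-line is well posed in $H^{-1}$.

## 1. Results

Fix $j\ge1$ and put $m=2j+1$ and $\mathcal L=\partial_t+(-1)^{j+1}\partial_x^m$. We study real solutions of
$$
\mathcal Lu+\tfrac12\partial_x(u^2)=0\quad(t,x>0),\qquad u(0)=u_0,\qquad B_\ell u(t,0)=\varphi_\ell(t)\quad(1\le \ell\le j),\tag{1}
$$
where
$$
B_\ell=\partial_x^{n_\ell}+\sum_{n<n_\ell}\gamma_{\ell n}\partial_x^n,\qquad 0\le n_1<\dots<n_j\le j,\qquad \gamma_{\ell n}\in\mathbb R .
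$$
Gaussian elimination puts any $j$ independent linear conditions on $u,\dots,\partial_x^ju$ in this form. The Dirichlet problem has $B_\ell=\partial_x^{\ell-1}$, and the Robin problem has $B_\ell=(\partial_x+\gamma_\ell)\partial_x^{\ell-1}$. The data $d=(u_0,\varphi)$ lie in
$$
\mathcal D^s=H^s(\mathbb R^+)\times\prod_{\ell=1}^jH^{\mu_{n_\ell}}(0,1),\qquad \mu_n=\mu_n(s)=\frac{s+j-n}{m}.
$$

### Previous work

The best thresholds for local well-posedness known to us are as follows.

| Problem | Previous result | This paper |
|---|---|---|
| Robin, $j\ge2$, equal $\gamma_\ell$ | $s>-j+\frac14$, Gallego–Kwak [GK] | $s\ge-j$ |
| Robin, $j\ge2$, distinct $\gamma_\ell$ | open [GK, Remark 3] | $s\ge-j$ |
| Dirichlet, $j\ge2$ | $s>-j+\frac14$, Himonas–Yan [HY1]; Cavalcante–Kwak [CK] for $j=2$ | $s\ge-j$ |
| Robin or Neumann, $j=1$ | $s>-\frac34$, Himonas–Yan [HY2] | $s\ge-1$ |
| Dirichlet, $j=1$ | $s\ge-\frac34$, Cavalcante [C], after [H, BSZ1] | $s\ge-1$ |

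For the Dirichlet problem with $j=1$ and exponentially decaying data, Bona, Sun and Zhang [BSZ2] reached $s>-1$. On the whole line the sharp threshold is $-1$ for $j=1$ [KV, M] and $-2$ for $j=2$ [K2]. For general $j$, [FHY] treats $s>-j+\frac14$ on the line.

### Solutions

Sobolev spaces on intervals are restriction spaces. Put $I_k=(k,k+2)$ for $k\in\mathbb Z$, and
$$
E^s_T(I)=C([0,T];H^s(I))\cap L^2(0,T;H^{s+j}(I)).
$$
For $\Omega=\mathbb R$ or $\mathbb R^+$, let $\mathcal U_T^s(\Omega)$ be the Banach space with norm
$$
\|u\|_{C([0,T];H^s(\Omega))}+\sup_{I_k\subset\Omega}\|u\|_{L^2(0,T;H^{s+j}(I_k))},
$$
where the norms over $I_k$ are required to tend to $0$ as $k\to+\infty$. We omit $T$ when $T=1$.

For $\theta\in C_c^\infty(0,T)$ write $u_\theta=\int\theta u\,dt$. Boundary traces are the distributions on $(0,T)$ given by $\langle\partial_x^nu(\cdot,0),\theta\rangle=\partial_x^nu_\theta(0)$.

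If $u\in L^2((0,T)\times(0,1))$ solves the differential equation in (1), then $\partial_x^mu_\theta\in L^2+\partial_xL^1$. Thus $u_\theta\in W^{2j,1}(0,1)\subset C^j[0,1]$. So the traces of order at most $j$ exist and depend continuously on such $u$.

A *solution* of (1) is a function $u\in C([0,T];H^{-j}(\mathbb R^+))\cap L^2_{\rm loc}([0,T]\times[0,\infty))$ that has $u(0)=u_0$ and satisfies the equation and the boundary conditions in distributions.

**Theorem 1.** Let $j\ge1$, $-j\le s<n_1+\frac12$ and $A>0$. There are $T\in(0,1]$ and a continuous map
$$
\Phi:\{d:\|d\|_{\mathcal D^s}<A\}\to\mathcal U^s_T(\mathbb R^+)
$$
with the following properties.

1. $u=\Phi(d)$ is a solution of (1).
2. Suppose $d$ is *smooth*, meaning $u_0\in C_c^\infty([0,\infty))$ and $\varphi_\ell\in C^\infty[0,1]$. Then $u\in\mathcal U^0_T(\mathbb R^+)$, and $u$ is the only solution in that space. Since smooth data are dense, $\Phi$ is the unique continuous extension of their solution map.
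3. There is a solution $v\in\mathcal U^s_T(\mathbb R)$ of the equation on the line such that $e^{ax}(u-v)\in E^s_T(\mathbb R^+)$ for some $a>0$.
4. If $j\ge2$ or $s\ge0$, then $\Phi$ is real analytic, and $u$ is the only solution having property 3 with this $v$.

For Robin conditions the range is $-j\le s<\frac32$, with the same data spaces as in [GK]. When $j=1$ and $s<0$, uniqueness is asserted only in the sense of property 2, which is also the sense used in [KV].

**Theorem 2.** Let $j\ge1$ and $s<-j$. There are $u_{0,N}\in C_c^\infty(\mathbb R^+)$ with $u_{0,N}\to0$ in $H^s$ whose solutions $u_N\in\mathcal U^0(\mathbb R^+)$ with $\varphi=0$ exist on $[0,1]$, but do not tend to $0$ in $C([0,T];H^s(\mathbb R^+))$ for any $T\in(0,1]$.

### Method

All dispersive waves travel to the left, so the influence of the boundary decays exponentially in $x$. We write $u=v+w$, where $v$ solves the *nonlinear* equation on the line. With an exponential weight, $\mathcal L$ becomes parabolic; this is Tosio Kato's observation [K1], used on the half-line in [BSZ2]. It lets us construct $w$ from the local smoothing norm of $v$ alone. No Bourgain-space estimate for a boundary operator is needed.

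For $j\ge2$ we construct $v$ in $H^{-j}(\mathbb R)$, which appears to be new for $j\ge3$. For $j=1$ we take $v$ from Killip and Vişan [KV] and construct the correction after a Miura transform, which makes the boundary condition nonlinear.

## 2. Standard facts and reductions

Let $S(t)$ be the Fourier multiplier $e^{it\xi^m}$, and let $\mathcal If=\int_0^tS(t-t')f(t')\,dt'$.

**(F1)** There is an extension operator $\mathsf E$ that is bounded $H^{s}(\mathbb R^+)\to H^{s}(\mathbb R)$ for all real $s$ [R]. After multiplying by a cutoff, $\mathsf Ef=0$ for $x<-1$.

**(F2)** If $|\mu|<\frac12$, indicator functions of intervals are uniformly bounded multipliers on $H^\mu(\mathbb R)$, and $C_c^\infty(0,1)$ is dense in $H^\mu(0,1)$.

**(F3)** On the line or an interval, if $s_1,s_2\ge0$, $s_3\le\max(s_1,s_2)$ and $s_3<s_1+s_2-\frac12$, then
$$
\|fg\|_{H^{s_3}}\lesssim\|f\|_{H^{s_1}}\|g\|_{H^{s_2}}+\|f\|_{H^{s_2}}\|g\|_{H^{s_1}}.
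$$
The first term suffices if $s_3\le\min(s_1,s_2)$. Also, for $s\ge0$,
$$
\|fg\|_{H^{s}}\lesssim\|f\|_{L^\infty}\|g\|_{H^{s}}+\|f\|_{H^{s}}\|g\|_{L^\infty}.
$$

**(F4)** The smoothing estimates of [KPV1], obtained by substituting $\tau=\xi^m$ on $|\xi|\ge1$, give for $s\ge-j$
$$
\sup_x\|\partial_x^nS(t)\phi\|_{H_t^{\mu_n(s)}(0,1)}+\|S(t)\phi\|_{\mathcal U^s(\mathbb R)}\lesssim\|\phi\|_{H^s}.
$$

**Tame estimates.** Call a multilinear estimate at level $s$ *tame* if each term on its right side has one factor at level $s$ and the others at a base level $s_0\le s$. Together with its case $s=s_0$, it implies the multilinear estimate for the norms $\|\cdot\|_{s_0}+\nu\|\cdot\|_s$, uniformly in $\nu\in(0,1]$.

Suppose the data of a polynomial fixed point equation with tame estimates are small at level $s_0$ and finite at level $s$. Taking $\nu$ small, the contraction principle shows that the small solution at level $s_0$ belongs to level $s$ and depends analytically on the data there.

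**Scaling.** For $0<\lambda\le1$, the function $\lambda^{2j}u(\lambda^mt,\lambda x)$ solves (1) with coefficients $\lambda^{n_\ell-n}\gamma_{\ell n}$ and data
$$
\lambda^{2j}u_0(\lambda x),\qquad \lambda^{2j+n_\ell}\varphi_\ell(\lambda^mt).
$$
We have $\|f(\lambda\cdot)\|_{H^{s'}}\le\lambda^{-1/2+\min(s',0)}\|f\|_{H^{s'}}$. Hence, for $s\ge-j$, the new data have norm $O(\lambda^{j-1/2}\|d\|_{\mathcal D^s})$.

Our constants depend on the $\gamma_{\ell n}$ only through an upper bound for their moduli. **It therefore suffices to construct $\Phi$ for small data, with $T=1$.**

## 3. The linear problem

In this section we allow $0\le n_1<\dots<n_j\le2j$, and assume
$$
s\ge-j,\qquad |\mu_{n_\ell}(s)|<\tfrac12\quad(1\le\ell\le j).\tag{2}
$$
The hypotheses of Theorem 1 imply (2).

If $u$ and $\mathcal Lu$ belong to $L^1_tH^s(0,1)$, then $u_\theta\in H^{s+m}(0,1)$. By (2), $s+m>n_j+\frac12$. So the traces of order at most $n_j$ exist and depend continuously on $(u,\mathcal Lu)$.

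Fix $\bar\mu<\frac12$ with $\bar\mu\ge\max(\mu_{n_1},\frac13)$, and put
$$
|u|_s=\sum_{n\le n_j}\|\partial_x^nu(\cdot,0)\|_{H^{\min(\mu_n,\bar\mu)}(0,1)} .
$$
This controls $Bu:=(B_\ell u(\cdot,0))_\ell$ in $\mathcal H^s:=\prod_\ell H^{\mu_{n_\ell}}(0,1)$.

**Lemma 3.** For $I=(-2,2)$ we have $|u|_s\lesssim\|u\|_{E^s(I)}+\|\mathcal Lu\|_{L^1_tH^s(I)}$.

*Proof.* Take $\chi\in C_c^\infty(I)$ equal to $1$ on $[-1,1]$. Then
$$
\chi u=S(t)(\chi u(0))+\mathcal I(\chi\mathcal Lu)+\mathcal Ig,\qquad g=[\mathcal L,\chi]u .
$$
The first term is covered by (F4). For the second, write $\mathcal If=\int_0^1\mathbf 1_{t>t'}S(t)S(-t')f(t')\,dt'$ and use (F4), (F2) and Minkowski's inequality.

The term $g$ is bounded in $L^2_tH^{s-j}$ and supported in $1\le|x|\le2$. Extend it by zero in time. On $\operatorname{Re}z=1$, the Laplace transform of $\mathcal Ig$ is $G_z*\hat g(z)$, where $G_z$ is the decaying fundamental solution of $z+(-1)^{j+1}\partial_x^m$.

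On each half-line, $G_z$ is a sum of terms $\pm m^{-1}\lambda^{-2j}e^{\lambda x}$ with $|\lambda|=|z|^{1/m}$ and $\operatorname{Re}(\lambda x)\le0$. For a cutoff $\tilde\chi$ supported in that half-line,
$$
\|\tilde\chi e^{\lambda x}\|_{H^{s'}}\lesssim|\lambda|^{s'}\qquad(s'\in\mathbb R).
$$
For integer $s'$ this follows by differentiation or integration by parts, and in general by interpolation. Taking $s'=j-s$ gives
$$
|\partial_x^n(G_z*\hat g(z))(0)|\lesssim|z|^{-\mu_n}\|\hat g(z)\|_{H^{s-j}} .
$$
Plancherel's theorem finishes the proof. ∎

**Lemma 4.** For $\operatorname{Re}z>0$, the equation $z+(-1)^{j+1}\lambda^m=0$ has no imaginary roots and exactly $j$ roots $\lambda_1,\dots,\lambda_j$ with negative real part. These are holomorphic in $z$ and satisfy $\operatorname{Re}\lambda_p\le-\sin(\pi/m)|z|^{1/m}$.

There is $z_0\ge1$ such that, for $\operatorname{Re}z\ge z_0$, the system $\sum_pB_\ell(\lambda_p)c_p=h_\ell$ has a unique solution, and
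$$
|c_p|\lesssim\sum_\ell|z|^{-n_\ell/m}|h_\ell| .
$$

*Proof.* With $\lambda=ik$ the equation reads $k^m=-iz$. It has one root in each sector $(2p-1)\pi/m<\arg k<2p\pi/m$, $1\le p\le m$. Exactly those with $p\le j$ lie in the upper half-plane. This proves the first assertions.

Moreover $\lambda_p=\omega^{p-1}\lambda_1$ with $\omega=e^{2\pi i/m}$, so
$$
\lambda_1^{-n_\ell}B_\ell(\lambda_p)=(\omega^{n_\ell})^{p-1}+O(|z|^{-1/m}).
$$
The leading matrix is a Vandermonde matrix with distinct nodes $\omega^{n_\ell}$. ∎

Define
$$
\|w\|_{\mathcal W^s}=\sup_{k\ge0}e^k\|w\|_{E^s(I_k)},\qquad \|f\|_{\mathcal N^s}=\sup_{k\ge0}e^k\|f\|_{L^1_tH^s(I_k)} .
$$
Let $\mathcal X^s$ be the Banach space with norm $\|w\|_{\mathcal W^s}+\|\mathcal Lw\|_{\mathcal N^s}+|w|_s$. A partition of unity shows that $e^{x/2}\mathcal W^s\subset E^s(\mathbb R^+)\subset\mathcal U^s(\mathbb R^+)$.

**Proposition 5.** There is a bounded linear map $\mathcal S:\mathcal N^s\times\mathcal H^s\to\mathcal X^s$, given by the same formula for all $s$, such that $w=\mathcal S(f,h)$ satisfies
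$$
\mathcal Lw=f,\qquad w(0)=0,\qquad Bw=h .
$$

*Proof. Boundary data.* We use the Laplace transform, as in [BSZ1]. By (F2) we may assume $h\in C_c^\infty(0,1)^j$. Enlarge $z_0$ so that $\operatorname{Re}\lambda_p\le-2$. Let $c_p(z)$ be given by Lemma 4 with right side $\hat h(z)$, and set
$$
\mathcal Kh=\frac1{2\pi i}\int_{\operatorname{Re}z=z_0}e^{zt}\sum_pc_p(z)e^{\lambda_p(z)x}\,dz .
$$
Then $\mathcal L\mathcal Kh=0$ and $B\mathcal Kh=h$. Moving the contour to the right shows that $\mathcal Kh=0$ for $t\le0$.

For $s'\ge0$ we have $\|e^{(\lambda_p+1)x}\|_{H^{s'}(\mathbb R^+)}\lesssim|z|^{(s'-1/2)/m}$. Plancherel's theorem and (F2) therefore give
$$
\|e^x\mathcal Kh\|_{L^2_tH^{s+m/2}(\mathbb R^+)}+|\mathcal Kh|_s\lesssim\|h\|_{\mathcal H^s}.
$$
By the equation, $\partial_t(e^x\mathcal Kh)$ is bounded in $L^2_tH^{s-m/2}$. Apply $\mathsf E$ and the embedding $L_t^2H^{s+m/2}\cap H_t^1H^{s-m/2}\subset C_tH^s$. It follows that $\mathcal K:\mathcal H^s\to\mathcal X^s$ is bounded.

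*Forcing.* Let $a>0$, $t\ge0$ and $\phi\in C_c^\infty$. Shifting the Fourier contour shows that $e^{ax}S(t)\phi$ is obtained from $e^{ax}\phi$ by the multiplier $e^{it(\xi+ia)^m}$. Since $\operatorname{Im}(\xi+ia)^m\ge c\langle\xi\rangle^{2j}-C$, Minkowski's inequality and density give
$$
\|e^{ax}\mathcal If\|_{E^s(\mathbb R)}\lesssim_a\|e^{ax}f\|_{L^1_tH^s}\tag{3}
$$
for compactly supported $f$.

Using a partition of unity and $\mathsf E$, write $f\in\mathcal N^s$ as the restriction of $\sum_{l\ge0}f_l$, where $f_l$ is supported in $[l-1,l+2]$ and $\|f_l\|_{L^1_tH^s}\lesssim e^{-l}\|f\|_{\mathcal N^s}$. Put $W=\sum_l\mathcal If_l$. Apply (3) with $a=2$ for $l\le k$ and with $a=\frac12$ for $l>k$. For $k\ge-2$ this gives
$$
\|W\|_{E^s(I_k)}\lesssim\Big(\sum_{l\le k}e^{-2(k-l)-l}+\sum_{l>k}e^{(l-k)/2-l}\Big)\|f\|_{\mathcal N^s}\lesssim e^{-k}\|f\|_{\mathcal N^s}.
$$
Lemma 3 bounds $|W|_s$. Set $\mathcal S(f,h)=W+\mathcal K(h-BW)$. ∎

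**Lemma 6.** Assume $n_j\le j$. Let $w\in L^2((0,T)\times\mathbb R^+)\cap C([0,T];H^{-j}(\mathbb R^+))$ satisfy $\mathcal Lw=0$, $w(0)=0$ and $Bw=0$. Then $w=0$.

*Proof.* Extend $w$ by zero to $t<0$; it still solves the equation. Fix $T'<T$ and $\theta\in C_c^\infty(-1,T)$ with $\theta=1$ on $[0,T']$. Put $W=\theta w$ and $F=\mathcal LW=\theta'w$. The Laplace transform $\hat W(z)$ is entire, and by the equation it takes values in $H^m(\mathbb R^+)$.

For $z=i\tau$ and $n\le j$, the trace inequality at length scale $\langle\tau\rangle^{-1/m}$ gives
$$
\langle\tau\rangle^{-(2n+1)/m}|\partial_x^n\hat W(z,0)|^2\lesssim\|\hat W\|_{L^2}^2+\langle\tau\rangle^{-2}\|\partial_x^m\hat W\|_{L^2}^2\lesssim\|\hat W\|_{L^2}^2+\|\hat F\|_{L^2}^2 .
$$
Since $2n+1\le m$, we get $BW\in H^{-1/2}(\mathbb R)$. This distribution is supported at $t=0$, so it vanishes.

For $\operatorname{Re}z\ge z_0$, extend $\hat F(z)$ by zero and put $g=G_z*\hat F(z)$. Then $\|g\|_{H^m}\lesssim|z|\|\hat F(z)\|_{L^2}$. The difference $\hat W(z)-g$ is a combination of the $e^{\lambda_px}$ with boundary values $-Bg$. By Lemma 4,
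$$
\|\hat W(z)\|_{L^2}\lesssim|z|\|\hat F(z)\|_{L^2}\lesssim|z|e^{-T'\operatorname{Re}z}.
$$
The Paley–Wiener theorem gives $W=0$ for $t<T'$. ∎

## 4. The equation on the line for $j\ge2$

We use a sum of two Bourgain spaces. This device is due to Bejenaru and Tao [BT], and Takamori Kato [K2] used a related space for $j=2$.

In this section hats denote space-time Fourier transforms and $\sigma=\tau-\xi^m$. Let $\Lambda$ be the multiplier $\langle\sigma\rangle$, and let $\|u\|_{X^{s,b}}=\|\langle\xi\rangle^s\langle\sigma\rangle^b\hat u\|_{L^2}$. Put
$$
\epsilon=\frac1{100m},\qquad b=\frac12+\epsilon,\qquad\beta=\frac18,\qquad\|u\|_Y=\|\langle\xi\rangle^{-j}\hat u\|_{L^2_\xi L^1_\tau},
$$
$$
\|u\|_Z=\big\|\min\big(\langle\xi\rangle^{-j}\langle\sigma\rangle^b,\langle\sigma\rangle^\beta\big)\hat u\big\|_{L^2}+\|u\|_Y,\qquad \|u\|_{Z^s}=\|\langle D_x\rangle^{s+j}u\|_Z .
$$
Thus $Z=(X^{-j,b}+X^{0,\beta})\cap Y$, and $X^{-j,b}\subset Z$. Functions with bounded, compactly supported Fourier transform are dense in $Z^s$. By (F4) and $b>\frac12$, we have $Z^s\subset\mathcal U^s(\mathbb R)$ for $s\ge-j$.

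**Proposition 7.** If $j\ge2$, then $\|\Lambda^{-1}\partial_x(uv)\|_Z\lesssim\|u\|_Z\|v\|_Z$.

*Proof.* **Block estimates.** We use dyadic blocks as in [T]. For $i=0,1,2$, let $f_i\ge0$ have unit $L^2$ norm and be supported where
$$
K_i\le|\xi_i|<2K_i,\qquad L_i\le\langle\sigma_i\rangle<2L_i .
$$
Here $K_i$ and $L_i\ge1$ are integer powers of $2$. Let $J$ be the integral of $f_0f_1f_2$ over $\sum\tau_i=\sum\xi_i=0$.

Write $K=\min K_i$, $H=\max K_i$ and $L=\max L_i$, and let $K_i\ll H$ mean $K_i\le H/16$. Since $(x+y)^m-x^m-y^m\sim x^{2j}y$ for $x\ge y\ge0$, a nonzero block satisfies
$$
L\gtrsim KH^{2j}.\tag{4}
$$
For $H\ge1$ and any two distinct indices $p,q$, we claim that
$$
J\lesssim(K\min_i L_i)^{1/2},\tag{5}
$$
$$
J\lesssim H^{-j}(L_pL_q)^{1/2}\quad\text{if }K_p\ll H,\tag{6}
$$
$$
J\lesssim H^{-(2j-1)/4}(L_pL_q)^{1/2}.\tag{7}
$$

Let $r$ be the third index. Fix $(\tau_r,\xi_r)$ and put $h(\xi_p)=\xi_p^m+\xi_q^m$, where $\xi_q=-\xi_p-\xi_r$. By Cauchy–Schwarz,
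$$
J^2\lesssim\min(L_p,L_q)\sup_{\tau_r,\xi_r}\big|\{\xi_p:\ |h(\xi_p)+\tau_r|\lesssim\max(L_p,L_q)\}\big|,
$$
with all frequencies restricted to the block. Choosing a pair that contains the smallest frequency and the smallest modulation gives (5). The other two bounds follow from three observations.

- If $K_p\ll H$ or $K_q\ll H$, then $|h'|\sim H^{2j}$. This gives (6), and hence (7).
- If $K_r\ll H$, then $|h'|\sim KH^{2j-1}$. The geometric mean of the resulting bound and (5) gives (7).
- If $K\sim H$, then $|h''|\sim H^{2j-1}$. The measure is then $O\big((\max(L_p,L_q)/H^{2j-1})^{1/2}\big)$, which gives (7).

**Decomposition.** Assume $\hat u,\hat v\ge0$. Write $u=u^A+u^B$, where $\hat u^A$ is the restriction of $\hat u$ to the set
$$
\{|\xi|\ge1,\ \langle\xi\rangle^{-j}\langle\sigma\rangle^b\le\langle\sigma\rangle^\beta\}.
$$
Then $\|u^A\|_{X^{-j,b}}+\|u^B\|_{X^{0,\beta}}\lesssim\|u\|_Z$. Split $v$ in the same way.

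We have $X^{0,\beta}\subset L^{8/3}_tL^2_x$ and $\partial_xL^1\subset H^{-j}$. Hence
$$
\partial_x(u^Bv^B)\in L^{4/3}_tH^{-j}\subset X^{-j,-1/4}\subset X^{-j,b-1},
$$
which settles this term.

By symmetry it remains to treat $u^Av^A$ (type AA) and $u^Bv^A$ (type BA). In both, $H\ge1$. Give the output, $u$ and $v$ the indices $0,1,2$, and argue by duality.

An input of type A contributes the factor $K_i^jL_i^{-b}$, and one of type B contributes $L_i^{-\beta}$. Let $C$ be the product of the two input factors, the output weight, and the bound for $J$. We must sum $C$ over blocks. Each $(K,H,L)$ corresponds to $O(\log^2(2L))$ blocks.

**Case 1: $K_0\ll H$ and $L_0=L$.** We estimate this part in $X^{0,\beta}\cap Y$. By (4),
$$
|\xi_0|\langle\sigma_0\rangle^{-1}\lesssim\langle\xi_1\rangle^{-j}\langle\xi_2\rangle^{-j}.
$$
So the Fourier transform of this whole part has $L^\infty_\xi L^1_\tau$ norm $O(\|u\|_Y\|v\|_Y)$. Since $\langle\xi\rangle^{-j}\in L^2$, the $Y$ bound follows.

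For $X^{0,\beta}$ the output weight is
$$
KL^{\beta-1}\lesssim H^{-2j}(KH^{2j})^{\beta+\epsilon}L^{-\epsilon}.
$$
For AA use (7) with the pair $(1,2)$. For BA use $J\lesssim(KL_2)^{1/2}$. In both cases
$$
C\lesssim H^{-(2j-1)/4}(KH^{2j})^{\beta+\epsilon}L^{-\epsilon}.
$$
This is summable over $L\ge1$, $K\le H$ and $H\ge1$, because
$$
m(\beta+\epsilon)-\frac{2j-1}4=\frac{3-2j}8+\frac1{100}<0 .
$$

In the remaining cases we estimate the output in $X^{-j,b}$. The output weight is then $K_0\langle K_0\rangle^{-j}L_0^{b-1}$.

**Case 2: $K_0\ll H$ and $L_0<L$.** Put $L'=\min(L_1,L_2)$. By (6), $J\lesssim H^{-j}(L_0L')^{1/2}$. Therefore
$$
C_{AA}\lesssim K\langle K\rangle^{-j}H^jL^{-1/2}(L_0/L)^\epsilon (L')^{-\epsilon},\qquad C_{BA}\lesssim K\langle K\rangle^{-j}L^{\epsilon-\beta}.
$$
By (4), the sums over modulations are $O(K^{1/2}\langle K\rangle^{-j})$ and $O(K\langle K\rangle^{-j})$. Both are summable in $K$, since $j\ge2$. As $K_1\sim K_2\sim H$, Cauchy–Schwarz applied to the two inputs handles the sum in $H$.

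**Case 3: $K_0\sim H$.** Note that $H^{-(2j-1)/4}\le H^{-3/4}$. For AA, apply (7) to the two smallest modulations:
$$
C\lesssim H^{1/4}K^jL^{\epsilon-1/2}\lesssim H^{-1/4}(KH^{2j})^{2\epsilon}L^{-\epsilon}.
$$
For BA the product of the weights is $O\big(HL_0^\epsilon(L_0L_2)^{-1/2}L_1^{-\beta}\big)$. If $L\in\{L_0,L_2\}$, then (5) and (4) give
$$
C\lesssim HK^{1/2}L^{\epsilon-1/2}\lesssim H^{1-j}(KH^{2j})^{2\epsilon}L^{-\epsilon}.
$$
If $L=L_1$, combine (5) and (7) with exponents $\frac14$ and $\frac34$ to get $J\lesssim K^{1/8}H^{-9/16}(L_0L_2)^{1/2}$. Then
$$
C\lesssim H^{7/16}K^{1/8}L^{\epsilon-1/8}\lesssim H^{7/16-j/4}(KH^{2j})^{2\epsilon}L^{-\epsilon}.
$$
All three bounds are $O\big(H^{-1/16}(KH^{2j})^{2\epsilon}L^{-\epsilon}\big)$. This is summable because $2m\epsilon<\frac1{16}$. ∎

**Corollary 8.** Let $j\ge2$ and $s\ge-j$. If $v_0\in H^s(\mathbb R)$ is small in $H^{-j}$, the equation on the line has a solution $v\in\mathcal U^s(\mathbb R)$ with $v(0)=v_0$. It depends analytically on $v_0$, does not depend on $s$, and satisfies $\|v\|_{\mathcal U^{-j}}\lesssim\|v_0\|_{H^{-j}}$.

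*Proof.* Fix $\psi\in C_c^\infty(\mathbb R_t)$ equal to $1$ on $[0,1]$. We have $\|\psi S(t)v_0\|_{Z^s}\lesssim\|v_0\|_{H^s}$ and
$$
\|\psi\,\mathcal IF\|_{Z^s}\lesssim\|\Lambda^{-1}F\|_{Z^s}.
$$
To see the latter, take $s=-j$. The spatial Fourier transform of $\mathcal IF$ is a constant times
$$
e^{it\xi^m}\int\frac{e^{it\sigma}-1}{\sigma}\hat F\,d\tau .
$$
The term containing $e^{it\sigma}$ on $|\sigma|>1$ is controlled because multiplication by $\psi$ is bounded on $X^{-j,b}$, $X^{0,\beta}$ and $Y$. After Taylor expansion on $|\sigma|\le1$, the other terms are free solutions multiplied by $t^n\psi/n!$. Their sum is $O(\|\Lambda^{-1}F\|_Y)$ in $X^{-j,b}$.

Since $\langle\xi_1+\xi_2\rangle^{s+j}\lesssim\langle\xi_1\rangle^{s+j}+\langle\xi_2\rangle^{s+j}$, Proposition 7 gives a tame estimate in $Z^s$ with base level $-j$. Now solve
$$
v=\psi S(t)v_0-\tfrac12\psi\,\mathcal I\partial_x(v^2)
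$$
by contraction. Since $Z\subset L^2_{\rm loc}$, the square is the ordinary pointwise one. ∎

## 5. Existence when $j\ge2$ or $s\ge0$

Let $d$ be small in $\mathcal D^s$.

If $j\ge2$, put $s_0=-j$ and let $v$ be the solution from Corollary 8 with datum $\mathsf Eu_0$.

If $j=1$ and $s\ge0$, put $s_0=s$. By [KPV2], small data in $H^s(\mathbb R)$ give KdV solutions on $[0,1]$ that lie in $X^{s,b}$ for some $b>\frac12$ and depend analytically on the data. Let $v$ be this solution with datum $\mathsf Eu_0$. By (F4), $v\in\mathcal U^s(\mathbb R)$.

In both cases (F3) gives the tame estimate
$$
\|\partial_x(fg)\|_{L^1_tH^s(I_k)}\lesssim\|f\|_{E^{s_0}(I_k)}\|g\|_{E^s(I_k)}+\|f\|_{E^s(I_k)}\|g\|_{E^{s_0}(I_k)}.\tag{8}
$$
By (8) and Lemma 3, $Bv$ belongs to $\mathcal H^s$, depends analytically on $u_0$, and is small in $\mathcal H^{s_0}$. Estimate (8) also shows that $(f,g)\mapsto\partial_x(fg)$ is tame from $\mathcal U^s\times\mathcal W^s$ to $\mathcal N^s$. By Proposition 5, the equation
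$$
w=\mathcal S\big(-\partial_x(vw+\tfrac12w^2),\ \varphi-Bv\big)
$$
can therefore be solved by contraction in $\mathcal X^s$.

The function $u=v+w$ solves (1), depends analytically on $d$, and has property 3. Also $\|u\|_{\mathcal U^{s_0}}\lesssim\|d\|_{\mathcal D^{s_0}}$. If $s<0$ and $d$ is smooth, tameness at level $0$ gives $u\in\mathcal U^0(\mathbb R^+)$.

## 6. Existence when $j=1$ and $-1\le s<0$

Put $\alpha=s+1$ and $q=-u/6$. The equation becomes $\mathcal Lq=6qq_x$. We use the following result.

**Theorem (Killip–Vişan [KV, Theorem 1.1]).** The KdV flow on Schwartz space extends to a jointly continuous map $\mathbb R\times H^{-1}(\mathbb R)\to H^{-1}(\mathbb R)$.

For $\kappa\ge1$, Gardner's form of the Miura map [MGK] is $M_\kappa(r)=r_x-2\kappa r+r^2$. If $q=M_\kappa(r)$, direct calculation gives
$$
\mathcal Lq-6qq_x=(\partial_x-2\kappa+2r)\big(\mathcal Lr-\partial_x(2r^3-6\kappa r^2)\big).\tag{9}
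$$
On the line, $\|(\partial_x-2\kappa)^{-1}(fg)\|_{L^2}\le\|f\|_{L^2}\|g\|_{L^2}$. Hence, if $q$ is small in $H^{-1}$, contraction gives a unique small $r=M_\kappa^{-1}q\in L^2$. Uniformly in $\kappa$,
$$
\|r\|_{L^2}^2\sim\int\frac{|\hat q(\xi)|^2}{\kappa^2+\xi^2}\,d\xi.\tag{10}
$$
The same bound shows that $\partial_x-2\kappa+2r$ is injective on $L^2$. By (F3) and tameness, $M_1^{-1}$ is analytic from $H^{\alpha-1}$ to $H^\alpha$ on such $q$. Write $G(r)=2r^3-6r^2$.

The next lemma combines Miura-map local smoothing, as in Buckmaster–Koch [BK], with the use of $\kappa$ to control frequency tails, as in [KV].

**Lemma 9.** Let $0\le\alpha<1$, and let $q$ be the Killip–Vişan solution with datum $q_0$. For small $\delta$, the map $q_0\mapsto R=M_1^{-1}q$ is continuous from
$$
\{q_0\in H^{\alpha-1}(\mathbb R):\|q_0\|_{H^{-1}}<\delta\}
$$
to $\mathcal U^\alpha(\mathbb R)$. Moreover $\mathcal LR=\partial_xG(R)$ and $\|R\|_{\mathcal U^0}\lesssim\|q_0\|_{H^{-1}}$. For Schwartz data, $R\in C^1_tH^n$ for all $n$.

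*Proof.* First let $q_0$ be Schwartz, and put $r=M_\kappa^{-1}q$ for as long as $q$ stays small in $H^{-1}$. The identity $r_x=q+2\kappa r-r^2$ shows that $r\in C^1_tH^n$ for all $n$. By (9) and injectivity, $\mathcal Lr=\partial_x(2r^3-6\kappa r^2)$. Hence, for smooth $\psi(x)$ bounded together with its derivatives,
$$
\frac d{dt}\int\psi r^2=\int\psi'''r^2-\int\psi'\,(3r_x^2+3r^4-8\kappa r^3).\tag{11}
$$
Taking $\psi=1$ shows that $A_\kappa=\|r(t)\|_{L^2}$ is constant. By (10) and continuity in time, $q$ stays small, and $A_\kappa\lesssim\delta$.

Now take $\psi=\tanh(x-k)$ and $\phi=\operatorname{sech}(x-k)$, so that $\psi'=\phi^2$. Write $\|\cdot\|$ for the norm of $L^2((0,1)\times\mathbb R)$, and put $D_\kappa^2=\|\phi r_x\|^2+\|\phi r^2\|^2$. Then (11) gives
$$
D_\kappa^2\lesssim A_\kappa^2+\kappa\|\phi r\|\,\|\phi r^2\|.
$$
For $\kappa=1$ this yields $D_1\lesssim A_1$. Hence $\|R\|_{\mathcal U^0}\lesssim\|q_0\|_{H^{-1}}$ and $\|\phi q\|\lesssim\delta$.

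For general $\kappa$, the identity $2\kappa r=r_x+r^2-q$ and Sobolev embedding give
$$
\kappa\|\phi r\|\lesssim D_\kappa+\delta,\qquad \|\phi r^2\|\le A_\kappa\|\phi r\|_{L^2_tL^\infty_x}\lesssim A_\kappa(A_\kappa+D_\kappa).
$$
Thus $D_\kappa^2\lesssim A_\kappa^2+\delta(A_\kappa+D_\kappa)^2$. For small $\delta$ we conclude that $D_\kappa\lesssim A_\kappa$.

Let $\chi_k$ be translates of a cutoff, with $\chi_k=1$ on $I_k$. Let $P_{>\kappa}$ be the projection to $|\xi|>\kappa$. Since $q=(r_x+r^2)-2\kappa r$,
$$
\|P_{>\kappa}(\chi_kq)\|\le\|\chi_k(r_x+r^2)\|+2\|\partial_x(\chi_kr)\|\lesssim A_\kappa .
$$
Also $\|P_{>\kappa}q\|_{L^\infty_tH^{-1}}\lesssim A_\kappa$ by (10). If $\alpha>0$, apply these bounds at $\kappa'=2^n\kappa$, $n\ge0$, multiply by $(\kappa')^{\alpha}$, and sum the squares. For every $0\le\alpha<1$ we obtain
$$
\|P_{>\kappa}q\|_{L^\infty_tH^{\alpha-1}}^2+\sup_k\|P_{>\kappa}(\chi_kq)\|_{L^2_tH^\alpha}^2\lesssim\int\frac{|\hat q_0(\xi)|^2}{(\kappa^2+\xi^2)^{1-\alpha}}\,d\xi .
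$$
The right side tends to $0$ as $\kappa\to\infty$, uniformly on compact subsets of $H^{\alpha-1}$.

Suppose Schwartz data converge in $H^{\alpha-1}$. For each fixed $\kappa$, the parts of $q$ and $\chi_kq$ with frequency at most $\kappa$ converge by the Killip–Vişan theorem, uniformly in $k$. So the solutions converge in $\mathcal U^{\alpha-1}(\mathbb R)$. By density, $q_0\mapsto q$ is continuous into that space.

Consequently $R$ depends continuously on $q_0$ in $C_tH^\alpha$. The identity $R_x=q+2R-R^2$ controls $R_x$ in $L^2_tL^1(I_k)$, and hence $R$ in $L^2_tL^\infty(I_k)$. By (F3) this controls $R^2$ in $L^2_tH^\alpha(I_k)$, and hence $R$ in $L^2_tH^{\alpha+1}(I_k)$.

These bounds are uniform in $k$ and apply equally to differences. This proves continuity into $\mathcal U^\alpha$. The equation and the bound for $R$ pass to the limit. ∎

### The boundary correction

Here $B_1=1$ or $B_1=\partial_x+\gamma$. Put $\tilde B=B_1(\partial_x-2)$, which has order $n_1+1\le2$. For $0\le\alpha\le1$,
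$$
\mu_{n_1+1}(\alpha)=\frac{\alpha-n_1}3=\mu_{n_1}(\alpha-1)\in\big[-\tfrac13,\tfrac13\big].
$$
Thus Section 3 applies to $\tilde B$ at level $\alpha$, and its boundary space is exactly the space containing $\varphi$. In the rest of this section, $\mathcal S$, $\mathcal X^\alpha$ and $|\cdot|_\alpha$ refer to $\tilde B$.

For $u=-6M_1(r)$, the boundary condition becomes
$$
\tilde Br+Q(r)=-\varphi/6,
$$
where $Q(r)=r^2|_{x=0}$ in the Dirichlet case and $Q(r)=(2rr_x+\gamma r^2)|_{x=0}$ in the Robin case. We need two tame estimates, for $0\le\alpha\le1$, with base level $0$.

*Interior estimate.* The inequality $\|f\|_{L^\infty}^2\lesssim\|f\|_{L^2}\|f\|_{H^1}$ gives $E^0(I_k)\subset L^4_tL^\infty(I_k)$. By (F3), on each $I_k$,
$$
\|\partial_x(f_1f_2f_3)\|_{L^1_tH^\alpha}\lesssim\sum_i\|f_i\|_{E^\alpha}\prod_{l\ne i}\|f_l\|_{E^0}.\tag{12}
$$
The analogous estimate holds for two factors.

*Boundary estimate.* The bilinear form associated with $Q$ is tame into $H^{(\alpha-n_1)/3}(0,1)$ for the norms $|\cdot|_\alpha+\|\cdot\|_{E^\alpha(I_0)}$. Indeed, $|r|_0$ controls $r(\cdot,0)$ in $H^{1/3}$, and (F3) applies as follows.

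- In the Robin case, use $H^{1/3}\cdot H^{\alpha/3}\subset H^{(\alpha-1)/3}$ for both terms.
- In the Dirichlet case with $\alpha<1$, choose $\bar\mu>\frac16+\frac\alpha3$. Then $H^{1/3}\cdot H^{\min((1+\alpha)/3,\bar\mu)}\subset H^{\alpha/3}$.
- In the Dirichlet case with $\alpha=1$, use the last inequality of (F3) and $\|r(\cdot,0)\|_{L^\infty}\lesssim\|r\|_{E^1(I_0)}$.

Let $d$ be small in $\mathcal D^s$, and let $R$ be given by Lemma 9 with $q_0=-\mathsf Eu_0/6$. By (12) and Lemma 3, $|R|_0$ is small, and the traces of $R$ depend continuously on $u_0$ in the norm $|\cdot|_\alpha$. Proposition 5 and the two tame estimates let us solve
$$
w=\mathcal S\Big(\partial_x[G(R+w)-G(R)],\ -\tfrac16\varphi-\tilde BR-Q(R+w)\Big)
$$
by contraction in $\mathcal X^\alpha$. Every interior term contains a factor $w$, which supplies the exponential decay.

Set $r=R+w$, $u=-6M_1(r)$ and $v=-6M_1(R)$. By (F3), $u\in\mathcal U^s(\mathbb R^+)$ depends continuously on $d$, and
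$$
u-v=-6(w_x-2w+2Rw+w^2)\in\mathcal W^s .
$$
Moreover $u(0)=u_0$, and
$$
\mathcal Lr=\partial_xG(r),\qquad\|r\|_{\mathcal U^0(\mathbb R^+)}\lesssim\|d\|_{\mathcal D^{-1}}.\tag{13}
$$

It remains to check that $u$ solves (1). If $d$ is smooth, then $q_0\in C_c^\infty$, so $R\in\mathcal U^1$. Tameness at $\alpha=1$ gives $r\in\mathcal U^1(\mathbb R^+)$, and hence $u\in\mathcal U^0(\mathbb R^+)$.

At this regularity $r\in C_tH^1$ and $r_t,r_{xxx}\in L^2_tH^{-1}_{\rm loc}$. So (9) holds by mollification, and $u$ solves KdV. Since $r\in L^2_tH^2(I_0)$, the traces of $r^2$ and $\partial_x(r^2)$ are the products of traces used in $Q$. So $B_1u(\cdot,0)=\varphi$.

For general $d$, approximate by smooth data. The equation and the traces pass to the limit, as noted in Section 1.

## 7. Uniqueness

**Lemma 10.** Let $s=0$, or let $j\ge2$ and $s=-j$. Let $u_1,u_2\in\mathcal U^s_T(\mathbb R^+)$ be solutions with the same data. If $e^{ax}(u_1-u_2)\in L^2(0,T;H^{s+j}(\mathbb R^+))$ for some $a>0$, then $u_1=u_2$.

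*Proof.* By rescaling we may take $a=1$. Put $w=u_1-u_2$. For small $T'$ let
$$
\Theta=\sup_{k\ge0}e^k\|w\|_{L^2(0,T';H^{s+j}(I_k))}<\infty,\qquad f=-\tfrac12\mathbf 1_{(0,T')}\partial_x\big((u_1+u_2)w\big).
$$
The local norms of $u_i$ tend to $0$ as $k\to\infty$. Hence
$$
\sup_k\|u_i\|_{L^2(0,T';H^{s+j}(I_k))}\to0\qquad\text{as }T'\to0 .
$$
By (F3), $\|f\|_{\mathcal N^s}\le o(1)\Theta$. Lemma 6 gives $w=\mathcal S(f,0)$ on $(0,T')$, so $\Theta\le o(1)\Theta$.

Thus $w=0$ for a short time. The argument can be restarted at any time up to which $w$ vanishes, so $w=0$ on $[0,T]$. ∎

This proves the uniqueness in property 4. For property 2 we add Kato's weighted energy argument [K1].

**Lemma 11.** If $u\in\mathcal U^0_T(\mathbb R^+)$ is a solution and $u_0$ has bounded support, then $e^xu\in L^2(0,T;H^j(\mathbb R^+))$.

*Proof.* For $\psi\in C_c^\infty(\mathbb R^+)$, integration by parts gives, with constants $c_n$,
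$$
\frac d{dt}\int\psi u^2+m\int\psi'|\partial_x^ju|^2=\sum_{n<j}c_n\int\psi^{(m-2n)}|\partial_x^nu|^2+\frac23\int\psi'u^3 .
$$
Mollification justifies this, since locally $u\in C_tL^2\cap L^2_tH^j$ and $\mathcal Lu\in L^1_tL^2$.

Let $\rho=e^{2x}/(1+\nu e^{2x})$ with $0<\nu\le1$. Let $\zeta\ge0$ be smooth, with $\zeta=0$ for $x\le1$ and $\zeta=1$ for $x\ge2$. We may take $\psi=\zeta\rho$. Indeed, the errors caused by a further cutoff inside $I_k$ vanish as $k\to\infty$, by the definition of $\mathcal U^0_T$.

The terms over $[1,2]$ are integrable in time, uniformly in $\nu$. Also $|\rho^{(n)}|\lesssim\rho'\le2\rho$ for $n\ge1$, and $\rho'$ is comparable to a constant on each unit interval $I$. On such an interval, for any $\eta>0$,
$$
\sum_{n<j}\|\partial_x^nu\|_{L^2(I)}^2+\|u\|_{L^3(I)}^3\le\eta\|\partial_x^ju\|^2_{L^2(I)}+C\|u\|_{L^2(I)}^2,
$$
where $C$ depends on $\eta$ and $\|u\|_{L^\infty_tL^2}$.

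Gronwall's inequality now bounds $\sup_t\int\zeta\rho u^2$ and $\int_0^T\!\int_2^\infty\rho'|\partial_x^ju|^2$ uniformly in $\nu$. Let $\nu\to0$. ∎

Lemmas 10 and 11 give the uniqueness in property 2. Together with Sections 5 and 6 and scaling, **this proves Theorem 1.** ∎

*Remark.* The class in property 2 contains every solution $u\in C([0,T];H^1(\mathbb R^+))$ with data in $\mathcal D^0$. Indeed, $V=S(t)\mathsf Eu_0-\mathcal I\mathsf E(uu_x)$ belongs to $\mathcal U^0_T$ by (F4). Lemmas 3 and 6 then give $u=V+\mathcal S(0,\varphi-BV)$.

## 8. Proof of Theorem 2

Fix $0\ne\phi\in C_c^\infty(\frac12,\frac32)$, and take $\eta\in C_c^\infty(I_0)$ with $\eta=1$ on $[\frac12,\frac32]$. Let $\varepsilon>0$ be small. Put $u_{0,N}=c_N\phi(x)\cos Nx$, with $c_N$ chosen so that $\|u_{0,N}\|_{H^{-j}(\mathbb R)}=\varepsilon$. Then $u_{0,N}\to0$ in $H^s$ for $s<-j$.

By Sections 5 and 6, the solutions $u_N$ with $\varphi=0$ exist on $[0,1]$, lie in $\mathcal U^0(\mathbb R^+)$, and satisfy $\|u_N\|_{E^{-j}(I_0)}\lesssim\varepsilon$.

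If $j\ge2$, put $y_N=u_N$. If $j=1$, put $y_N=u_N+6r_N^2=-6(\partial_x-2)r_N$, with $r_N$ as in Section 6. By (8) in the first case, and by (12) and (13) in the second,
$$
\|y_N-u_N\|_{E^{-j}(I_0)}+\|\mathcal Ly_N\|_{L^1_tH^{-j}(I_0)}\lesssim\varepsilon^2 .\tag{14}
$$

We have $[\partial_x^m,\eta]y=m\,\partial_x^{2j}(\eta'y)$ up to terms of order at most $2j-1$. Also $(-1)^{j+1}\partial_x^{2j}\langle D_x\rangle^{-2j}+1$ has order $-2$. For $y=y_N$, mollification therefore gives
$$
\frac d{dt}\|\eta y\|_{H^{-j}}^2=2\langle\eta\mathcal Ly,\eta y\rangle_{H^{-j}}-m\int(\eta^2)'y^2+O\big(\|y\|_{H^{-1}(I_0)}\|y\|_{L^2(I_0)}\big).
$$
Integrate in time and use (14). For $0\le t\le T\le1$,
$$
\|\eta u_N(t)\|_{H^{-j}}^2=\varepsilon^2-m\int_0^t\!\!\int(\eta^2)'u_N^2+O\big(\varepsilon^3+\varepsilon\|u_N\|_{L^2(0,T;H^{-1}(I_0))}\big),\tag{15}
$$
with constants independent of $N$, $T$ and $\varepsilon$.

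Suppose $u_N\to0$ in $C([0,T];H^s(\mathbb R^+))$. Since $u_N$ is bounded in $L^2((0,T)\times I_0)$, interpolation gives
$$
u_N\to0\quad\text{in }L^2(0,T;H^{-1}(I_0)).\tag{16}
$$
Testing the equation against $\eta^2$ gives
$$
\frac12\int_0^t\!\!\int(\eta^2)'u_N^2=\langle u_N(t)-u_N(0),\eta^2\rangle+(-1)^j\int_0^t\langle u_N,\partial_x^m(\eta^2)\rangle\,dt'.
$$
The right side tends to $0$ uniformly for $t\le T$. So (15) yields
$$
\|\eta u_N(t)\|_{H^{-j}}^2\ge\varepsilon^2-C\varepsilon^3-o(1)
$$
uniformly on $[0,T]$. If $C\varepsilon<\frac12$, this contradicts (16). ∎
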